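\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{defi}[theor]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[theor]{Remarks}
\newtheorem{Example}[theor]{Example}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\VV}{\mathbb V}
\newcommand{\PP}{\mathbb P}
\newcommand{\oQ}{\overline{\QQ}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\FU}{\mathfrak U}
\newcommand{\bM}{\mathbf M}
\newcommand{\bk}{\mathbf k}
\newcommand{\HL}{\mathrm{HL}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Sparsity of algebraic points in Hodge loci}
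\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the algebraic points of degree and logarithmic height at most $B$ in the Hodge locus of a variation of mixed Hodge structure of geometric origin lie on at most $B^c$ strict special subvarieties. This follows from a similar bound for the points where the periods satisfy an unexpected relation of bounded degree. No case of the Hodge conjecture is assumed. As a corollary, almost all hypersurfaces over $\QQ$ of given dimension and degree, ordered by height, satisfy the Hodge conjecture.
\end{abstract}
\maketitle

\section{Introduction.}

\subsection{Hodge loci}
Let $S$ be a smooth irreducible quasi-projective variety over $\oQ\subset\CC$. Let $\VV$ be an admissible graded-polarizable variation of mixed $\ZZ$-Hodge structure on $S$, free of rank $n$, and let $(\cV,\nabla,F^\bullet)$ be the associated algebraic filtered bundle with regular singular connection. A point $s$ of a closed irreducible subvariety $Y\subset S_\CC$ is \emph{Hodge generic in $Y$} if the dimension of the Mumford--Tate group of $\VV_s$ is maximal among the points of $Y$. The \emph{Hodge locus} $\HL(S,\VV)$ is the set of complex points which are not Hodge generic in $S$.

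The Hodge locus is a countable union of algebraic subvarieties, the \emph{strict special subvarieties} of $S$. In the pure case this is the theorem of Cattani, Deligne and Kaplan \cite{CDK}, which Klingler \cite{Kl} and Bakker, Klingler and Tsimerman \cite{BKT} derived from the tameness of period maps. For the mixed case see \cite{BPS}. We are concerned with variations which come from geometry, in the following weak sense.

\begin{defi}
The variation $\VV$ is \emph{of geometric type} if
\begin{itemize}
\item[(i)] $S$ and $(\cV,\nabla,F^\bullet)$ are given with a model over a number field $k$;
\item[(ii)] over a dense open subset of $S$, every composition factor of $(\cV,\nabla)$ occurs in the Gauss--Manin connection of a smooth projective morphism defined over $\oQ$.
\end{itemize}
\end{defi}

The basic example is $R^jf_*\ZZ$ modulo torsion, for $f$ smooth projective over $\oQ$. After shrinking $S$, the cohomology of any quasi-projective family, or family of pairs, is also of geometric type.

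For a smooth projective family the Hodge conjecture predicts more than the algebraicity of the special subvarieties. Exceptional Hodge tensors should be visible in the Galois action on \'etale cohomology, so by Hilbert's irreducibility theorem few algebraic points should lie in the Hodge locus (see \cite[\S5]{An96}). The results above say nothing about this, because $S(\oQ)$ is itself countable. Even the existence of a Hodge generic point in $S(\oQ)$ was proved only recently, by Baldi, Binyamini and Urbanik \cite{BBU}.

\subsection{Algebraic points of Hodge loci}
Fix a projective embedding of $S$, and let $h$ be the absolute logarithmic Weil height. For $B\ge2$ put
$$S(B):=\{s\in S(\oQ)\;:\;[\QQ(s):\QQ]\le B,\ h(s)\le B\}.$$
Our main result is the following.

\begin{theor}\label{main}
Let $\VV$ be of geometric type. There is a constant $c$ with the following property. For every $B\ge2$ there is a finite collection of closed irreducible subvarieties of $S$, defined over $\oQ$ and of total degree at most $B^c$, such that every point of $S(B)$ is Hodge generic in one of them.

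In particular $\HL(S,\VV)\cap S(B)$ is contained in at most $B^c$ strict special subvarieties.
\end{theor}

\begin{cor}\label{count}
Let $\VV$ be of geometric type.
\begin{itemize}
\item[(1)] The Mumford--Tate groups at the points of $S(B)$ fall into at most $B^c$ isomorphism classes over $\QQ$.
\item[(2)] If $S$ is a curve, $\HL(S,\VV)$ contains $O((\log X)^c)$ points of any given degree and of multiplicative height at most $X$.
\item[(3)] Let $S$ be open in $\PP^r$, and let all strict special subvarieties have codimension at least $e\geq 1$. Then $\HL(S,\VV)$ contains $O(X^{r+1-e}(\log X)^c)$ of the $\asymp X^{r+1}$ rational points of multiplicative height at most $X$.
\end{itemize}
\end{cor}

\begin{rems}
(1) The closest earlier result is \cite{BBU}. It shows that the Hodge generic algebraic points are analytically dense, and that for $S\subset\PP^1$ they have density one among the positive integers. It rests on the theorems of Bombieri and Andr\'e on $G$-functions \cite{Bo,An89}, which apply to points very close to a fixed base point. As far as we know, it was open whether a positive proportion of the rational points is Hodge generic, even for $S\subset\PP^1$.

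(2) For abelian schemes, Masser \cite{Ma89,Ma96} proved that the points of $S(B)$ with an extra endomorphism, or an extra relation between sections, lie on a hypersurface of degree $B^c$. Theorem~\ref{main} extends this to Hodge tensors of any weight. Masser first bounds the size of the endomorphism or of the relation. No such bound is known for Hodge tensors, and we neither use nor prove one.

(3) The theorem gives no information on a prescribed point, nor on transcendental points. The Zilber--Pink conjecture for $\VV$ and the question of the fields of definition of special subvarieties remain open.
\end{rems}

\begin{Example}
A polynomial bound is the right order of growth. For the Kummer variation on $\mathbb G_m$ the Hodge locus consists of the roots of unity, and $\asymp B^2$ of them have degree at most $B$. If one adds the constant Kummer extension attached to $2$, the Hodge locus contains all powers of $2$. So the power of $\log X$ in Corollary~\ref{count}(2) cannot be removed.
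\end{Example}

\subsection{Relations between periods}
For $s\in S(\oQ)$ let $P(s):\VV_{s,\CC}\to\cV_{s,\CC}$ be the comparison isomorphism. In a rational basis of $\VV_s$ and a $k(s)$-basis of $\cV_s$ it is the period matrix. A \emph{period relation} at $s$, defined over a number field $K\supset k(s)$, is a polynomial $\lambda$ in $n^2$ variables over $K$ with $\lambda(P(s))=0$.

Let $Y\ni s$ be a smooth irreducible locally closed subvariety over $\oQ$. We call $\lambda$ \emph{functional along $Y$} if $\lambda(P(s)g)=0$ for all $g$ in the monodromy group of $\VV_{|Y}$ at $s$. For $Y$ affine, this means that $\lambda$ is the specialization of an identity between the period functions on $Y$, with coefficients in $\oQ[Y]$. Indeed the monodromy orbit of $\lambda$ spans the fibre of a flat bundle of polynomials defined over $\oQ$.

\begin{theor}\label{periods}
Let $\VV$ be of geometric type, with monodromy trivial modulo $3$, and let $\delta\ge1$. There is a constant $c$ with the following property. For every $B\ge2$ there is a finite collection of smooth irreducible affine locally closed subvarieties of $S$, defined over $\oQ$ and of total degree at most $B^c$, such that each $s\in S(B)$ lies on a member $Y$ along which all period relations at $s$ of degree at most $\delta$, defined over a field of degree at most $B$, are functional.
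\end{theor}

The condition on the monodromy holds after a finite \'etale cover. The important point is that the heights of the relations are arbitrary.

The main ingredient in the proof is a local statement, Theorem~\ref{local}. A relation confines the value of a fundamental matrix of $\nabla$ to a hypersurface. That value then has better algebraic approximations than Dirichlet's principle predicts. We show that this cannot happen at a set of points of $S(B)$ which lies on no hypersurface of degree $B^c$. The heights of the approximations go to infinity, which is why the heights of the relations disappear.

The shape of the determinant argument comes from OpenAI's proof that $\pi$ has irrationality exponent $2$ \cite{OA}, which builds on Roth's method and on Laurent's interpolation determinants \cite{La}. We take from it the use of many centres and of approximations at separated scales, and the alternative between colliding rows and high powers of the approximation errors. Twisted heights and Chow forms are used as in \cite{FW,EF}, and Wronskians as in Shidlovskii's lemma. The elimination of the constant periods on a power of the base is an idea of \cite{BBU}; see also \cite{DZ}. The role of Roth's lemma is played by Lemma~\ref{jets}, whose small loss makes the final bound polynomial.

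\subsection{Hypersurfaces}
For the universal family of hypersurfaces we obtain:

\begin{cor}\label{hyp}
Let $\PP^r$ parametrize the hypersurfaces of dimension $j\ge1$ and degree $d\ge3$, with $(j,d)\ne(2,3)$. Among the $\asymp X^{r+1}$ hypersurfaces $V$ over $\QQ$ of multiplicative height at most $X$, all but $O(X^r(\log X)^c)$ are smooth and have the following properties.
\begin{itemize}
\item[(1)] The Mumford--Tate group of $H^j_{\mathrm{prim}}(V,\QQ)$ is the identity component of the group of similitudes of the intersection form.
\item[(2)] The Hodge conjecture holds for $V$, and for all powers of $V$ if $j$ is odd.
\end{itemize}
Moreover, for each prime $\ell$, the $\ell$-adic Mumford--Tate conjecture holds for a set of these hypersurfaces of density one.
\end{cor}

In \cite{BBU} these properties are obtained for an analytically dense set of hypersurfaces over $\oQ$.

\section{Reduction of Theorem~\ref{periods} to a local statement}

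For a place $w$ of a number field $L$, the absolute value $|\cdot|_w$ extends the usual or the $p$-adic one, and $n_w:=[L_w:\QQ_w]/[L:\QQ]$. Norms of vectors and matrices are maximum norms. The height on affine space is $h(x)=\sum_wn_w\log\max(1,\|x\|_w)$. We write $M_n$ for the space of $n\times n$ matrices.

\subsection{Charts and boxes}
A \emph{chart} consists of the following data over a number field $k\ni\sqrt{-1}$:
\begin{itemize}
\item a smooth, geometrically irreducible, closed subvariety $U\subset\mathbb A^r$;
\item a subset $z=(z_j)$ of the coordinates which defines an \'etale map $U\to\mathbb A^{\dim U}$;
\item a variation of geometric type on $U$ with monodromy trivial modulo $3$, and a basis of its bundle $\cV$.
\end{itemize}
We define $U(B)$ using the affine height. A \emph{$B$-box} $\Omega\subset U(\CC)$ is the image, under a holomorphic section of $z$, of a polydisc with centre $(c_j)$ and radii $(r_j)$, where $|c_j|\le B$ and $e^{-B}\le r_j\le1$. We require that the section extend to a neighbourhood of the closed polydisc of radii $8r_j$. This defines $2\Omega$ and $8\Omega$. A product of charts, with the external direct sum of the variations, is a chart, and a product of boxes is a box.

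\emph{From now on the constants implied by $O(\cdot)$ depend only on the charts and on $\delta$.}

\begin{lem}\label{cover}
Let $\VV$ be as in Theorem~\ref{periods}. There are finitely many charts $U$, open in $S$, such that $S(B)$ is covered by $B^{O(1)}$ sets $U(B')\cap\Omega$, where $B'=B^{O(1)}$ and $\Omega$ is a $B'$-box.
\end{lem}

\begin{proof}
Choose a smooth compactification $\bar S$ with strict normal crossing boundary, to which $\cV$ extends as a vector bundle. Cover $\bar S$ by affine open sets $\bar U$ on which the bundle is trivial, with \'etale coordinates $z$ in which the boundary is $z_1\cdots z_e=0$. Enlarging $k$ and completing $z$ to a system of generators makes $U=\bar U\cap S$ a chart.

By compactness, $\bar S(\CC)$ is covered by finitely many $z$-polydiscs whose closed doubles lie in the corresponding $\bar U(\CC)$. A point $s\in S(B)$ in such a polydisc lies in $U(O(B))$. By Liouville's inequality $|z_j(s)|\ge e^{-O(B^2)}$ for $j\le e$. Finally, the part of a fixed disc where $|z_j|\ge e^{-O(B^2)}$ is covered by $O(B^2)$ discs of radius at least $e^{-O(B^2)}$, whose closed eightfold enlargements avoid $0$ and stay in the double disc.
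\end{proof}

\subsection{Monodromy}
Let $Y$ be a closed irreducible subvariety of a chart $U$, and let $s_0\in Y^\sm$. Let $G\subset GL(\cV_{s_0})=GL_n$ be the Zariski closure of the monodromy group of $Y^{\sm}$, and put $\gamma:=\dim G$.

\begin{lem}\label{group}
The group $G$ is connected and contained in $SL_n$. There is an integer $\kappa\ge1$, depending only on $n$, such that $G\subset M_n$ has degree at most $\kappa$, and a nonzero function on $G$ given by a polynomial of degree at most $D$ vanishes at $1$ to order at most $\kappa D$.
\end{lem}

\begin{proof}
The congruence subgroup of level $3$ is neat, so $G$ is connected. Its image in $GL(\mathrm{Gr}^W)$ is semisimple \cite[4.2.9]{De}, and the kernel is unipotent. Hence its Lie algebra has a basis of nilpotent matrices $X_1,\dots,X_\gamma$. The map $(t_i)\mapsto\prod\exp(t_iX_i)$ from $\mathbb A^\gamma$ to $G$ is dominant, sends $0$ to $1$, and is polynomial of degree at most $n^3$. Both bounds follow.
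\end{proof}

\subsection{The local statement}
Let $Y$ be defined over a number field $K\supset k$, with $[K:\QQ]\le B$ and $\deg Y\le B$. Call a subset of $Y$ \emph{negligible} if some polynomial of degree $B^{O(1)}$ with coefficients in $K$ vanishes on it but not on $Y$. Taking norms, it is enough to find such a polynomial over an extension of $K$ of degree $B^{O(1)}$. A union of $B^{O(1)}$ negligible sets is negligible.

We will use that the differentials of the polynomials of degree at most $\deg Y$ vanishing on $Y$ span the conormal space at every smooth point. In particular the singular locus of $Y$ is negligible.

\begin{theor}\label{local}
Let $\Omega$ be a $B$-box, $Y_0$ a connected component of $Y^\sm(\CC)\cap\Omega$, and $s_0\in Y_0\cap U(K)$. Let $\Pi$ be the fundamental matrix of $\nabla$ on $8\Omega$ with $\Pi(s_0)=1$. Let $\Sigma$ be the set of $y\in Y_0\cap U(B)$ for which some polynomial on $M_n$ of degree at most $\delta$, with coefficients in a number field of degree at most $B$, vanishes at $\Pi(y)$ but not on $\Pi(y)G$. Then $\Sigma$ is negligible.
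\end{theor}

\subsection{Proof of Theorem~\ref{periods} assuming Theorem~\ref{local}}
Call $y\in Y^\sm\cap U(B)$ \emph{exceptional} if some period relation $\lambda_y$ at $y$, of degree at most $\delta$ and defined over a field of degree at most $B$, is not functional along $Y^\sm$. We first show that the exceptional points in a $B$-box $\Omega$ form a negligible set.

The box is a connected component of the preimage of a polydisc under $z$. By the Thom--Milnor bound, $Y^\sm(\CC)\cap\Omega$ therefore has $B^{O(1)}$ connected components. So it is enough to treat the set $\Sigma$ of exceptional points in one component $Y_0$. Choose $s_0\in\Sigma$ and adjoin it to $K$. On $\Omega$ the period matrix is $\Pi(y)P_0$ with $P_0=P(s_0)$. For $y\in\Sigma$ we have
$$\lambda_y(\Pi(y)P_0)=0,\qquad\lambda_y(\Pi(y)gP_0)\ne0\ \text{ for some }g\in G.$$

Let $\mathcal A$ be the space of polynomials of degree at most $\delta$ on $M_n$, and $l:=\dim\mathcal A$. For $(y_1,\dots,y_l)\in\Sigma^l$, the polynomials $\mu_i(X):=\lambda_{y_i}(\Pi(y_i)X)$ all vanish at $P_0$, so they are linearly dependent. Let $j$ be minimal with $\mu_1\wedge\dots\wedge\mu_j=0$. Consider the polynomial map
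$$(X_1,\dots,X_l)\longmapsto\lambda_{y_1}(X_1\,\cdot)\wedge\dots\wedge\lambda_{y_j}(X_j\,\cdot)\in\textstyle\bigwedge^j\mathcal A.$$
It has degree at most $l\delta$, is defined over a field of degree at most $B^l$, and vanishes at $(\Pi(y_i))_i$. It does not vanish on $\prod_i\Pi(y_i)G$. Indeed, for a suitable $g\in G$ the polynomial $\lambda_{y_j}(\Pi(y_j)g\,\cdot)$ is nonzero at $P_0$, so it is not in the span of the independent elements $\mu_1,\dots,\mu_{j-1}$.

The monodromy group of $(Y^\sm)^l$ has Zariski closure $G^l$. Theorem~\ref{local} for $Y^l\subset U^l$ thus gives a polynomial $Q$ over $K$, of degree $B^{O(1)}$, which vanishes on $\Sigma^l$ but not on $Y^l$. Choose $y_1,\dots,y_i\in\Sigma$, with $i\geq 0$ maximal, such that $Q(y_1,\dots,y_i,\cdot)$ does not vanish on $Y^{l-i}$. Then $i<l$. The points $y\in Y$ for which $Q(y_1,\dots,y_i,y,\cdot)$ vanishes on $Y^{l-i-1}$ form a proper closed subset containing $\Sigma$. It is cut out by polynomials of degree at most $\deg Q$ over $K(y_1,\dots,y_i)$. Hence $\Sigma$ is negligible.

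Now fix one of the charts of Lemma~\ref{cover}, and start with $Y=U$. We have found a polynomial $Q_Y$ over $K$ of degree $B^{O(1)}$, not vanishing on $Y$, which vanishes at the singular points and at the exceptional points in all the boxes of that lemma. Put $Y\setminus\{Q_Y=0\}$ in the collection; it has the same monodromy group as $Y^\sm$. Repeat with the irreducible components of $Y\cap\{Q_Y=0\}$. Their number, their degrees and the degrees of their fields of definition are $B^{O(1)}$. The process stops after at most $\dim S+1$ steps. Degrees in $U$ and in $S$ agree up to a bounded factor, so the theorem follows.\qed

\section{Three estimates}

\subsection{Taylor coefficients}
On a chart, define matrices $A_\alpha$ over $k[U]$ by $\partial_z^\alpha\Pi=A_\alpha\Pi$ for any fundamental matrix $\Pi$. Parallel transport from a point $x$ is given by
$$\Pi_x(\zeta):=\sum_\alpha\frac{A_\alpha(x)}{\alpha!}\,\zeta^\alpha,\qquad\zeta=z-z(x).$$
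The next lemma is the standard fact that $\nabla$ is a $G$-connection (see \cite{An89}).

\begin{lem}\label{taylor}
There is a constant $c_0=O(1)$ with the following property. For $x\in U(B)$ there are numbers $r_w(x)\in(0,1]$, indexed by the places of $k(x)$, such that $\sum n_w\log(1/r_w(x))\le B^{O(1)}$ and, for $\alpha\ne0$,
$$\|A_\alpha(x)/\alpha!\|_w\;r_w(x)^{|\alpha|}\le\begin{cases}p^{\,c_0\lfloor\log_p|\alpha|\rfloor}&\text{if }w\mid p,\\ 2^{-|\alpha|}&\text{if }w\mid\infty.\end{cases}$$
\end{lem}

\begin{proof}
We have $A_{\alpha+e_j}=\partial_jA_\alpha+A_\alpha A_{e_j}$. So, for some integer $c_1$, the entries of $c_1^{|\alpha|}A_\alpha$ are polynomials of degree $O(|\alpha|)$ with integral coefficients and archimedean lengths at most $e^{O(|\alpha|)}|\alpha|!$. Also $|\alpha!|_p^{-1}\le p^{|\alpha|/(p-1)}$. At the archimedean places, and above any fixed finite set of primes, we can thus take $r_w^{-1}=c_2\max(1,\|x\|_w)^{c_2}$. At another place with $\|x\|_w>1$ we have $\|x\|_w\ge p^{1/B}$, and we can take $r_w^{-1}=\|x\|_w^{B+c_2}$.

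It remains to show that $r_w=1$ works when $p$ is large and $x$ is $w$-integral. For large $p$ the chart and the connection have good reduction. A Gauss--Manin connection then defines a convergent isocrystal \cite{Og}, so its solutions at the generic point for the Gauss norm converge on the open unit polydisc. This property passes to subquotients and extensions, so it holds for $\nabla$. The theorem of Dwork and Robba \cite{DR} then bounds the Gauss norm of $A_{ie_j}/i!$ by $p^{(n-1)\lfloor\log_pi\rfloor}$. The operators $\partial_z^\beta/\beta!$ preserve integral functions. Treating one variable at a time, Leibniz's rule therefore bounds the Gauss norm of $A_\alpha/\alpha!$ by $p^{c_0\lfloor\log_p|\alpha|\rfloor}$, with $c_0=n\dim U$. The Gauss norm of a regular function bounds its values at integral points.
\end{proof}

\subsection{Approximation on a subvariety}
For $q\ge0$ and complex vectors $\xi,\theta$, put
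$$\operatorname{dist}_q(\xi,\theta):=\max\bigl(e^{-q},\min(1,\|\xi-\theta\|)\bigr).$$

\begin{lem}\label{approx}
Let $K'\subset\CC$ be a number field containing $\sqrt{-1}$, and $\nu:=1/[K':\QQ(\sqrt{-1})]$. Let $Z$ be a closed, geometrically irreducible subvariety of affine space, defined over $K'$ and of dimension $\gamma-1$. Let $\theta\in Z(\CC)$ and let $E\ge1$ be an integer. There is a constant $C$ such that for every $q\ge0$ some $\xi\in Z(\oQ)$ satisfies
$$E\,h(\xi)+\nu\,\operatorname*{mean}_{\xi'}\log\operatorname{dist}_q(\xi',\theta)\le-\frac{\nu q}{\gamma E^{\gamma-1}\deg Z}+C,$$
where $\xi'$ runs through the conjugates of $\xi$ over $K'$.
\end{lem}

\begin{proof}
Embed the projective closure of $Z$ by the monomials of degree at most $E$. The image $\bar Z$ has degree $E^{\gamma-1}\deg Z$. Let $v$ be the place given by $K'\subset\CC$, so that $n_v=\nu$. Write a complex vector as $y=y'+y''$, with $y'$ on the line defined by $\theta$ and $y''$ orthogonal to it. At $v$, replace the standard Hermitian norm $|\cdot|$ by $(e^{-2q}|y'|^2+|y''|^2)^{1/2}$. This gives a semipositive metric on $\mathcal O(1)$ and a normalized height $h_q$. The ratio of the new norm to the old one is comparable to $\operatorname{dist}_q(\cdot,\theta)$, uniformly in $q$. So on $Z$ the height $h_q$ equals the left-hand side above up to a bounded term. On $\bar Z\setminus Z$ it is bounded below.

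Up to a constant, the height $h_q(\bar Z)$ is the sum over all places of the logarithmic norms of the Chow form $\Phi(u_1,\dots,u_\gamma)$ of $\bar Z$. At an archimedean place, this is the mean of $\log|\Phi|$ over the product of the dual unit spheres \cite[\S4.3]{BGS}. Only the term at $v$ depends on $q$. There the linear forms $u_i$ are bounded, and are within $e^{-q}$ of forms vanishing at $\theta$. As $\theta\in\bar Z$, we get $|\Phi|\le Ce^{-q}$. Hence $h_q(\bar Z)\le-\nu q+C$, for another constant $C$.

Zhang's inequality \cite[Theorem 5.2]{Zh} states that the infimum of $h_q$ on $\bar Z(\oQ)$ is at most $h_q(\bar Z)/(\gamma\deg\bar Z)$. For large $q$, a point within $1$ of the infimum lies in $Z$. For bounded $q$ there is nothing to prove.
\end{proof}

\subsection{Jets on the monodromy group}
Let $G$ and $\kappa$ be as in Lemma~\ref{group}. Let $W(D)$ be the space of functions on $G$ given by polynomials of degree at most $D$. Let $\FU$ be the enveloping algebra of $\operatorname{Lie}G$, acting by left-invariant differential operators, and let $\FU_k$ be its part of order at most $k$. Given positive integers $E$, $1/\eps$ and $m$, put
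\begin{equation}\label{degrees}
b:=8\kappa E/\eps,\qquad d_j:=b^{m+1-j},\qquad D_j:=Ed_j,\qquad W:=\bigotimes_{j=1}^mW(D_j).
\end{equation}

\begin{lem}\label{jets}
Let $\cG\subset W$ be stable under the diagonal action of $G$ by left translations, and let $g\in G^m$. The functionals $\phi\mapsto((u_1\otimes\dots\otimes u_m)\phi)(g)$ with $u_j\in\FU_{\eps d_j}$ span a subspace of $\cG^\vee$ of dimension at least $b^{-\gamma m}\dim\cG$.
\end{lem}

\begin{proof}
Right translations by $G^m$ preserve $W$, commute with left translations, and preserve the order of a point distribution. So we may assume $g=1$. Then $\cG^\vee$ is a quotient of $\FU^{\otimes m}$. It is a left $\FU$-module, in which $X\in\operatorname{Lie}G$ acts by the sum of the left multiplications by $X$ in the $m$ factors.

Fix $j$. For $\bk=(k_1,\dots,k_{j-1})$ and $0\le k\le\infty$, let $J(\bk;k)\subset\cG^\vee$ be the image of
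$$\FU_{k_1}\otimes\dots\otimes\FU_{k_{j-1}}\otimes\FU_k\otimes\FU\otimes\dots\otimes\FU.$$
By Lemma~\ref{group}, $J(\bk;\infty)=J(\bk;\kappa D_j)$. Write $\bk+k$ for the result of adding $k$ to every entry. Then
\begin{equation}\label{trade}
J(\bk;k)\subset\FU_k\,J(\bk+k;0),\qquad\FU_k\,J(\bk;0)\subset J(\bk+k;k).
\end{equation}
The second inclusion is clear. The first follows by induction on $k$: multiplication by $X$ in the $j$-th factor is the action of $X$ minus the multiplications by $X$ in the other factors.

Next, for any subspace $A\subset\cG^\vee$,
\begin{equation}\label{growth}
\dim\FU_{bk}A\le b^\gamma\dim\FU_kA.
\end{equation}
To see this, take bases $(X_1,\dots,X_\gamma)$ of $\operatorname{Lie}G$ and $(a_i)$ of $A$. Order the pairs $(\alpha,i)$ by $|\alpha|$, then lexicographically. Call $(\alpha,i)$ standard if $X^\alpha a_i$ is not in the span of the preceding elements. The standard pairs with $|\alpha|\le k$ index a basis of $\FU_kA$. Since commutators have lower order, a standard pair stays standard when entries of $\alpha$ are decreased. The map $(\alpha,i)\mapsto(\lfloor\alpha/b\rfloor,i)$ has fibres of size at most $b^\gamma$, and \eqref{growth} follows.

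Take $A=J(\bk+\kappa D_j;0)$ and $k=\eps d_j/2$, so that $k\le\kappa D_j\le bk$. By \eqref{trade} and \eqref{growth},
$$\dim J(\bk;\infty)\le b^\gamma\dim J(\bk+2\kappa D_j;\eps d_j/2).$$
Apply this for $j=1,\dots,m$ in turn, starting from $\cG^\vee$. At the end, the order in the $j$-th factor is $\eps d_j/2+2\kappa E\sum_{i>j}d_i$, which is at most $\eps d_j$.
\end{proof}

\section{Proof of Theorem~\ref{local}}

We may assume $\Sigma\ne\emptyset$. Then $\gamma\ge1$ and $a:=\dim Y\ge1$. Let $\tilde\Sigma\subset Y\cap U(B)$ be the finite set of all conjugates over $K$ of points of $\Sigma$. It is enough to find a complex polynomial of degree $B^{O(1)}$ which vanishes on $\tilde\Sigma$ but not on $Y$, since the ideals of both sets are defined over $K$.

\subsection{Local parameters}
We may assume that every polynomial of degree at most $\deg Y$ which vanishes on $\tilde\Sigma$ vanishes on $Y$. These polynomials then form the kernel of the evaluation map at $\tilde\Sigma$. By Cramer's rule, the reduced echelon basis of this kernel has height $B^{O(1)}$, and it is defined over $K$.

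Choose $a$ of the coordinates $z_j$, say $t=(t_1,\dots,t_a)$, which are generically \'etale coordinates on $Y$. Choose $r-a$ basis polynomials $Q_i$ whose Jacobian determinant $J$, with respect to the other coordinates of $\mathbb A^r$, does not vanish on $Y$. The zeros of $J$ are negligible, and we remove them from $\Sigma$ and $\tilde\Sigma$. Put $Y^\circ:=Y\setminus\{J=0\}$.

For $x\in\tilde\Sigma$, let $x(\tau)$ be the local parametrization of $Y$ with $x(0)=x$ and $t(x(\tau))=t(x)+\tau$. By the quantitative implicit function theorem there are radii $\rho_w(x)\in(0,1]$ with
\begin{equation}\label{radii}
\sum_wn_w\log(1/\rho_w(x))\le B^{O(1)}
\end{equation}
such that, for $\|\tau\|_w<\rho_w(x)$, the series $x(\tau)$ converges and $\|x(\tau)-x\|_w$ is at most $r_w(x)$, and less than $e^{-B}$ if $w$ is archimedean. Indeed one can take for $\rho_w(x)$ the number $r_w(x)\min(1,|J(x)|_w)^2$, divided by $\max(1,\|x\|_w,\|Q_i\|_w)^{B^{O(1)}}$ and, at the archimedean places, by $e^{B^{O(1)}}$. Parallel transport along $Y$ is given by
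$$T_x(\tau):=\Pi_x\bigl(z(x(\tau))-z(x)\bigr).$$

\subsection{The approximations}
Let $\cP\subset Y^\sm\times GL_n$ be the Zariski closure of the graph of $\Pi_{|Y_0}$. It is defined over $K$, because the Taylor series of $\Pi$ at $s_0$ is. As $\nabla$ has regular singularities, its differential Galois group on $Y^\sm$ is $G$. So $\cP$ is a $G$-torsor stable under parallel transport, with fibre $\cP_y=\Pi(y)G$ at $y\in Y_0$. In particular $G=\cP_{s_0}$ is defined over $K$.

For $y\in\Sigma$, the given polynomial cuts out a hypersurface of $\cP_y$. Let $Z_y$ be an irreducible component through $\Pi(y)$. It is closed in $M_n$, of dimension $\gamma-1$ and of degree at most $\kappa\delta$. It is defined over a field $K_y\supset K(y)$ of degree $B^{O(1)}$. Put $\nu_y:=1/[K_y:\QQ(\sqrt{-1})]$ and $\nu:=\min_y\nu_y\geq B^{-O(1)}$. Set
$$E:=32\cdot2^\gamma\gamma\kappa\delta,\qquad\eps:=\frac1{4\gamma\kappa\delta E^{\gamma-1}},\qquad\text{so that}\quad(2/E)^\gamma=\eps/8.$$
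Both $E$ and $1/\eps$ are $O(1)$.

Let $m$ and $\Lambda$ be positive integers, to be chosen in \S\ref{end} in terms of $B$. We use the notation \eqref{degrees}, and put $R:=\dim W$ and $D:=\sum D_j$. Note that $\log D=O(m)$. Let $N$ be an integer which will tend to infinity, and put
$$H:=\Lambda N,\qquad q_j:=H/d_j.$$
\emph{The letter $C$ denotes constants which may depend on all the data except $N$.}

By Lemma~\ref{approx} there are points $\xi_{y,j}\in Z_y(\oQ)$, for $1\le j\le m$, with
\begin{equation}\label{gain}
\sum_{j=1}^m\Bigl(D_jh(\xi_{y,j})+\nu_yd_j\operatorname*{mean}_{\xi'}\log\operatorname{dist}_{q_j}(\xi',\Pi(y))\Bigr)\le-4\eps\nu_ymH+C.
\end{equation}
Here $\xi'$ runs through the conjugates of $\xi_{y,j}$ over $K_y$. For each $x\in\tilde\Sigma$, fix $y=y(x)\in\Sigma$ and $\sigma_x\in\mathrm{Gal}(\oQ/K)$ with $x=\sigma_xy$. Put $\xi^x_j:=\sigma_x\xi_{y,j}\in\cP_x$.

\subsection{The interpolation matrix}
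Let $\cW$ be the flat bundle on $Y^\sm$ whose fibre at $x$ consists of the functions on $\cP_x^m$ given by polynomials of degree at most $D_j$ in the $j$-th matrix $X_j$. A point of $\cP_x$ identifies this fibre with $W$, and the monodromy then acts by diagonal left translations.

Choose $R$ monomials $\phi(X_1,\dots,X_m)$ which form a basis of $\cW$ at the generic point. The \emph{columns} are the functions $F_c=t^\mu\phi$ with $|\mu|\le N$. Their number is
$$M=R\binom{N+a}a.$$

The Lie algebra of $G$ acts on polynomials on $M_n$ by differentiating right multiplication. This action preserves degrees and commutes with left multiplication. The \emph{rows} are the triples $(x,\alpha,u)$, where $x\in\tilde\Sigma$, $\alpha\in\mathbb N^a$ with $|\alpha|<N$, and $u=u_1\otimes\dots\otimes u_m$ with $u_j$ in a fixed $K$-basis of $\FU_{\eps d_j}$. The entry in row $(x,\alpha,u)$ and column $c$ is the algebraic number
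\begin{equation}\label{entry}
[\tau^\alpha]\ (uF_c)\bigl(x(\tau);T_x(\tau)\xi^x_1,\dots,T_x(\tau)\xi^x_m\bigr),
\end{equation}
where $[\tau^\alpha]$ denotes the coefficient of $\tau^\alpha$.

\begin{prop}\label{zero}
If $N$ is large and the matrix has rank less than $M$, then some polynomial of degree at most $2aB\,b^{\gamma m}$ vanishes on $\tilde\Sigma$ but not on $Y$.
\end{prop}

\begin{proof}
A linear relation between the columns gives a nonzero section $F$ of $\cW$ on $Y^\circ$. Let $\cG$ be the smallest flat subbundle containing $F$, and $e$ its rank. It is generically spanned by $e$ derivatives $\nabla_t^\beta F$ with $|\beta|<R$. Their exterior product $\omega$ is a nonzero section of $\bigwedge^e\cG\subset\bigwedge^e\cW$.

Let $x\in\tilde\Sigma$. Each $u$ defines a functional on $\cW_x$, namely $\phi\mapsto(u\phi)(\xi^x_1,\dots,\xi^x_m)$. By \eqref{entry}, the pairing of $F$ with the flat extension of this functional vanishes at $x$ to order at least $N$. The fibre $\cG_x$ is stable under monodromy, hence under $G$. By Lemma~\ref{jets}, at least $b^{-\gamma m}e$ coordinates of $F$, in a suitable flat frame of $\cG$, vanish to order at least $N$. So $\omega$ vanishes at $x$ to order at least
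$$\mu_0:=b^{-\gamma m}e(N-R).$$

Each $\nabla_t^\beta F$ is a combination of finitely many fixed sections of $\cW$, with coefficients polynomials of degree at most $N$ in $t$. Pair $\omega$ with fixed generators of $\bigwedge^e\cW^\vee$, and multiply by a fixed power of $J$. We obtain a polynomial $Q$ of degree at most $eN+C$, not vanishing on $Y$, whose restriction to $Y$ vanishes to order at least $\mu_0$ on $\tilde\Sigma$.

Let $\pi:Y\to\mathbb A^a$ be a general linear projection. It is finite, and \'etale at $\tilde\Sigma$. The norm of $Q$ under $\pi$ is a nonzero polynomial of degree at most $B(eN+C)$, which vanishes to order at least $\mu_0$ on $\pi(\tilde\Sigma)$. The Waldschmidt--Skoda inequality (see \cite{Wa}, or \cite{ELS}) states that if a nonzero polynomial of degree $d$ vanishes to order $\mu_0$ on a finite subset of $\CC^a$, then this subset lies on a hypersurface of degree at most $ad/\mu_0$. We pull this hypersurface back by $\pi$.
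\end{proof}

\subsection{Upper bounds for a maximal minor}
Suppose that the matrix has rank $M$, and let $\Delta\ne0$ be an $M\times M$ minor. From now on, rows are rows of this minor. Let $L$ be a finite Galois extension of $K$ containing the fields $K_y$ and the coordinates of the $\xi_{y,j}$. For a place $w$ of $L$ put
$$\Theta_w(x):=\Bigl(\frac{B_w\max(1,\|x\|_w)}{\rho_w(x)}\Bigr)^N\prod_j\max(1,\|\xi^x_j\|_w)^{D_j},$$
where $B_w=B+8$ if $w$ is archimedean and $B_w=1$ otherwise. By \eqref{radii},
\begin{equation}\label{theta}
\sum_wn_w\log\Theta_w(x)\le NB^{O(1)}+\sum_jD_jh(\xi_{y(x),j}).
\end{equation}

\subsubsection{Finite places}
Let $w\mid p$. An entry involves products of at most $D$ entries of $\Pi_x$, truncated at order $N$. If $\alpha_1,\dots,\alpha_D$ have total length less than $N$, then for each $i\geq1$ at most $\min(D,\lfloor N/p^i\rfloor)$ of them have length at least $p^i$. By Lemma~\ref{taylor} and the choice of $\rho_w$, every entry in a row $(x,\alpha,u)$ is therefore bounded by $C_p\theta_p\Theta_w(x)$, where
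$$\log\theta_p:=c_0\log p\sum_{i\ge1}\min(D,\lfloor N/p^i\rfloor).$$
The factor $C_p$ comes from the coefficients of the polynomials $u\phi$. It is independent of $N$, and equals $1$ for almost all $p$. Hence
\begin{equation}\label{finite}
|\Delta|_w\le(C_p\theta_p)^M\prod_{\text{rows}}\Theta_w(x).
\end{equation}
The estimates of Chebyshev and Mertens give
\begin{equation}\label{primes}
\sum_p\log\theta_p=O(N(1+\log D))=O(Nm).
\end{equation}

\subsubsection{Archimedean places}
These correspond bijectively to the embeddings $\iota:L\to\CC$ which fix $\sqrt{-1}$, and they all have the same weight. Call a row $(x,\alpha,u)$ \emph{good for $\iota$} if $\iota\sigma_x$ is the identity on $K_y$, where $y=y(x)$. A given row is good for a proportion $\nu_y$ of the embeddings. For a good row put
$$\eta_\iota(x):=\prod_j\operatorname{dist}_{q_j}(\iota\xi^x_j,\Pi(y))^{d_j}.$$

\begin{prop}\label{arch}
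Let $w$ be the place defined by $\iota$, and $M':=2^{-\eps m}RB\binom{mH+a}a$. Then
$$|\iota\Delta|\le C^MM!\;e^{mHM'}\prod_{\text{rows}}\Theta_w(x)\prod_{\text{good rows}}\eta_\iota(x)e^{2\eps mH}.$$
\end{prop}

\begin{proof}
By Lemma~\ref{taylor} and Cauchy's inequalities, the entries of any row are at most $C\Theta_w(x)$. We use this for the rows which are not good.

If some row is good, then $\iota$ fixes $K$. A good row is sent by $\iota$ to the expression \eqref{entry} at the point $y\in Y_0$, with $\xi^x_j$ replaced by $\iota\xi^x_j\in Z_y$. Write $\iota\xi^x_j=\Pi(y)g_j$ with $g_j\in G$. Then $T_y(\tau)\iota\xi^x_j=\Pi(y(\tau))g_j$. Moreover $y(\tau)$ stays in $2\Omega$ for $\|\tau\|<\rho_w(x)$.

Choose a basis of $W(D_j)$ which extends a basis of the functions vanishing at $1$ to order at least $d_j$. Call the other basis elements \emph{low}. Since $G$ has $\gamma$ algebraically independent coordinates and $d_j\ge\gamma$, the proportion of low elements is at most
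$$\binom{d_j-1+\gamma}\gamma\Big/\binom{Ed_j+\gamma}\gamma\le(2/E)^\gamma=\eps/8.$$
Let $(\psi_\beta)$ be the product basis of $W$. Call $\beta$ \emph{atypical} if more than $\eps m$ of its factors are low, and \emph{typical} otherwise. By Chernoff's bound, at most $(\exp(1)/8)^{\eps m}R\le2^{-\eps m}R$ indices are atypical.

If a factor $\psi$ is not low, $u_j\psi$ vanishes at $1$ to order at least $(1-\eps)d_j$. Since $\operatorname{dist}_{q_j}\ge e^{-q_j}$ and $q_jd_j=H$, we get
$$|u_j\psi(g_j)|\le C\max(1,\|g_j\|)^{D_j}\operatorname{dist}_{q_j}(g_j,1)^{d_j}e^{\eps H}.$$
For a low factor the same bound holds trivially, with $e^H$ in place of $e^{\eps H}$. Multiplication by $\Pi(y)$ changes norms and distances by bounded factors. Hence, with $g=(g_1,\dots,g_m)$,
\begin{equation}\label{psi}
|u\psi_\beta(g)|\le C\,\eta_\iota(x)\prod_j\max(1,\|\iota\xi^x_j\|)^{D_j}\cdot\begin{cases}e^{2\eps mH}&\text{if $\beta$ is typical,}\\ e^{mH}&\text{in all cases.}\end{cases}
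\end{equation}

For $x'\in8\Omega$ and $g'\in G^m$, expand
$$F_c\bigl(x';\Pi(x')g'_1,\dots,\Pi(x')g'_m\bigr)=\sum_\beta f_{c,\beta}(x')\,\psi_\beta(g').$$
The functions $f_{c,\beta}$ are holomorphic on $8\Omega$ and bounded by $C(B+8)^N$. They do not depend on the row. As $u$ commutes with left multiplication, the entries of our good row are
$$\sum_\beta u\psi_\beta(g)\cdot[\tau^\alpha]f_{c,\beta}(y(\tau)).$$
Write $f_{c,\beta}=f'_{c,\beta}+f''_{c,\beta}$, where $f'_{c,\beta}$ is the Taylor polynomial of degree $mH$ in $z$ at the centre of the box. On $2\Omega$ we have $|f''_{c,\beta}|\le4^{-mH}C(B+8)^N$.

Split each good row into two vectors. The first collects the terms with $\beta$ typical, and the terms $f''_{c,\beta}$ with $\beta$ atypical. By \eqref{psi} and Cauchy's inequalities, its entries are at most $C\Theta_w(x)\eta_\iota(x)e^{2\eps mH}$. The second collects the terms $f'_{c,\beta}$ with $\beta$ atypical. Its entries are at most $C\Theta_w(x)\eta_\iota(x)e^{mH}$.

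The second vector is a combination of vectors $(\lambda(f'_{c,\beta}))_c$, where $\beta$ is atypical and $\lambda$ is a linear form on the polynomial functions of degree at most $mH$ on $Y$. These functions form a space of dimension at most $\deg Y\binom{mH+a}a$, by \cite{Ch}. So the second vectors of all the good rows lie in one subspace of $\CC^M$ of dimension at most $M'$.

Expand $\iota\Delta$ by multilinearity. There are at most $2^M$ terms, and any term with more than $M'$ vectors of the second kind is zero. Each remaining term satisfies the required bound.
\end{proof}

\subsection{End of the proof}\label{end}
Apply the product formula to $\Delta$, using \eqref{finite} and Proposition~\ref{arch}. As $\iota$ runs through the embeddings for which a row is good, $\iota\xi^x_j$ runs uniformly through the conjugates of $\xi_{y,j}$ over $K_y$. By \eqref{gain} and \eqref{theta}, the factors attached to this row contribute at most
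$$NB^{O(1)}-4\eps\nu_ymH+2\eps\nu_ymH+C$$
to $\sum n_w\log|\Delta|_w$. Together with \eqref{primes}, this gives
$$0\le M\bigl(NmB^{O(1)}-2\eps\nu mH+\log M+C\bigr)+mHM'.$$
We have $H=\Lambda N$, $\log M=o(N)$ and $M'/M\le2^{-\eps m}B(m\Lambda)^a$. So if the matrix has rank $M$ for arbitrarily large $N$, then
$$2\eps\nu\le\frac{B^{c_3}}\Lambda+2^{-\eps m}B(m\Lambda)^a,$$
where $c_3=O(1)$ depends on neither $m$ nor $\Lambda$.

Choose $\Lambda=B^{O(1)}$ so that the first term on the right is less than $\eps\nu$. Then choose $m=O(\log B)$ so that the second is less than $\eps\nu$. With these choices the matrix has rank less than $M$ for all large $N$. Proposition~\ref{zero} provides a polynomial of degree at most $2aB\,b^{\gamma m}=B^{O(1)}$ which vanishes on $\tilde\Sigma$ but not on $Y$. This proves Theorem~\ref{local}, and with it Theorem~\ref{periods}.\qed

\section{Hodge generic points: proof of Theorem~\ref{main} and of its corollaries}

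\begin{proof}[Proof of Theorem~\ref{main}]
A fixed finite \'etale cover preserves Mumford--Tate groups, and changes $B$ and the degrees of subvarieties by bounded factors. So we may assume that the monodromy is trivial modulo $3$. Apply Theorem~\ref{periods} with $\delta=n^3$ and with $B$ multiplied by $[k:\QQ]$. Let $s\in S(B)$, and let $Y\ni s$ be the subvariety given by that theorem. We show that $s$ is Hodge generic in the closure of $Y$.

On the universal cover of $Y$, identify all the fibres with $V:=\VV_{s,\QQ}$. The Mumford--Tate groups $\bM_y\subset GL(V)$ are connected. They are contained in a group $\bM$, with equality for very general $y$ \cite{An92}. We must prove that $\bM_s=\bM$.

Let $e:=\dim\bM_s$. The line $\bigwedge^e\operatorname{Lie}\bM_s$ in $\bigwedge^e\operatorname{End}V$ is a sub-mixed Hodge structure at $s$. It is therefore spanned by a rational vector $v\in W_{2j}\cap F^j_s$, for some $j$. An isomorphism $P:V_\CC\to\cV_{s,\CC}$ sends $v$ to a vector $P\cdot v$ in $\bigwedge^e\operatorname{End}\cV_{s,\CC}$, and $\det(P)^eP\cdot v$ is polynomial in $P$, of degree $ne\le n^3$. The Hodge filtration of $\cV_s$ is defined over $k(s)$. So the condition $P(s)\cdot v\in F^j$ is a set of period relations of degree at most $n^3$ over $k(s)$. They are functional along $Y$. Hence the whole monodromy orbit of $v$ lies in $W_{2j}\cap F^j_s$.

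The rational span of this orbit injects into $\mathrm{Gr}^W_{2j}$, and its image consists of Hodge classes at $s$. The polarization is definite on it, and the monodromy preserves a lattice. So the monodromy acts on it through a finite group, which is trivial by Lemma~\ref{group}. By the theorem of the fixed part \cite[(4.19)]{SZ}, $v$ is a Hodge class of type $(j,j)$ at every point of $Y$.

It follows that $\bM$ stabilizes the line $\QQ v$, hence the subspace $\operatorname{Lie}\bM_s$. Thus $\bM_s$ is normal in $\bM$. A faithful representation of $\bM/\bM_s$ carries a continuous family of mixed Hodge structures, whose Hodge numbers are constant. It is of type $(0,0)$ at $s$, hence at a very general point. So $\bM$ acts trivially on it, and $\bM_s=\bM$.

If $s\in\HL(S,\VV)$, the closure of $Y$ is then contained in $\HL(S,\VV)$. Being irreducible, it lies in one of the countably many strict special subvarieties.
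\end{proof}

\begin{proof}[Proof of Corollary~\ref{count}]
Two Hodge generic points of one irreducible subvariety have isomorphic Mumford--Tate groups, which gives (1). For (2) and (3), take $B$ of order $\log X$. For (3), use also that a subvariety of $\PP^r$ of dimension $a$ and degree $d$ contains at most $d(2X+1)^{a+1}$ rational points of multiplicative height at most $X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{hyp}]
The monodromy group of the universal smooth hypersurface is Zariski dense in the symplectic or the orthogonal group of $H^j_{\mathrm{prim}}$ \cite{Be}. The generic Mumford--Tate group contains the identity component of that group, and the homotheties. So it is the identity component of the group of similitudes. There are $O(X^r)$ singular hypersurfaces of height at most $X$, and (1) follows from Corollary~\ref{count}(3) with $e=1$.

If (1) holds, $V$ has no nonzero primitive Hodge class, and the rest of its cohomology is spanned by the powers of the hyperplane class. For $j$ odd, the tensor invariants of the symplectic group are generated by the intersection form. Its dual is a K\"unneth component of the diagonal, and is algebraic. This proves (2).

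Finally, outside a thin subset of $\PP^r(\QQ)$, which has density zero, the $\ell$-adic Galois image contains the geometric monodromy group \cite[\S10.6, \S13.1]{Se}. It acts by similitudes, with multiplier of infinite order. The identity component of its Zariski closure is then the group in (1), with scalars extended to $\QQ_\ell$.
\end{proof}

\end{document}
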